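\documentclass[12pt]{amsart}
\usepackage{amssymb}

\title{An unstable periodicity theorem for finite complexes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{definition}[equation]{Definition}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}

\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Tel}{Tel}
\newcommand{\Z}{\mathbf{Z}}

\begin{document}

\begin{abstract}
A finite complex which is acyclic for Morava $K$-theory $K(n)$ has no reduced homology below dimension $n+1$, but the standard examples are very highly connected. For every prime and every $n$ we construct such a complex with its bottom cell in dimension $n+2$. It has no $v_i$-periodic homotopy for $i\le n$, and among finite complexes with this property its connectivity is the lowest possible. Nullification with respect to this one finite complex is the same as nullification with respect to the suspensions of all $p$-torsion spaces which are acyclic for the telescopes $T(1),\dots,T(n)$. We deduce an unstable periodicity theorem: the suspension of any finite $(n+1)$-connected $p$-torsion complex receives a map from an arbitrarily highly connected finite complex which is an isomorphism on $v_i$-periodic homotopy for all $i\le n$.
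\end{abstract}

\maketitle

\section{Introduction}

In \cite{MIT} Mitchell showed that there are finite complexes of every type, and in \cite{HS} Hopkins and Smith showed that a finite complex of type $n$ has a $v_n$-self map. It follows that the $p$-local spectra which are acyclic for the telescopes $T(0),\dots,T(n)$ are generated by a single finite complex of type $n+1$, see \cite{MIL}. These are theorems about spectra. They apply to spaces only after suspending, and they do not say how many suspensions are needed.

The unstable theory was developed by Bousfield in \cite{B94} and \cite{B01}. He chooses a finite $p$-torsion complex $V$ of type $n+1$ and studies the nullification functor $P_{\Sigma V}$, which is an unstable form of the finite localization $L_n^f$. He proves that this functor depends only on $n$ and on the dimension of the bottom cell of $\Sigma V$. Let $d_n$ denote the least possible value of this dimension. Most theorems of the subject hold for spaces, or in dimensions, above $d_n$, and such a bound is still present in the work of Heuts \cite{HEU} and of Barkan, Heuts and Shi \cite{BHS}.

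Bousfield showed that $d_n\ge n+2$. Cohen and Neisendorfer \cite{CN} desuspended the Adams map far enough to give $d_1=3$ at odd primes. For general $n$ the constructions of Mitchell and of Smith (see \cite{RAV}) give complexes whose connectivity grows very rapidly, and we know of no earlier upper bound for $d_n$ which is polynomial in $n$. The same issue appears in the algebra of the unstable Adams--Novikov spectral sequence. In his work on the unstable Morava change of rings theorem, Thompson \cite{TH} shows that $v_n$ is a map of unstable comodules on $BP_*(S^m)/I_n$ once $m\ge 2(p^n-1)/(p-1)+1$, and remarks that this estimate is not sharp.

If infinite complexes are allowed then the answer is known. Ravenel and Wilson \cite{RW} showed that $K(\Z/p,m)$ is $K(n)$-acyclic exactly when $m>n$, and Carmeli, Schlank and Yanovski \cite{CSY1} proved the same thing for $T(n)$. This leaves the question of whether the acyclicity of these spaces is accounted for by finite complexes, as it would be stably. In this paper we show that it is, for all $m\ge n+2$.

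Fix a prime $p$ and an integer $n\ge 1$. A space is {\em $p$-torsion} if its reduced integral homology is $p$-primary torsion. We call a connected $p$-torsion space $Z$ {\em $n$-acyclic} if $\widetilde{T(i)}_*Z=0$ for $1\le i\le n$. For a finite complex this is the same as $\widetilde{K(n)}_*Z=0$. We call a simply connected $p$-torsion space {\em $n$-trivial} if its $v_i$-periodic homotopy groups vanish for $1\le i\le n$. The terms $Q$-null and $Q$-acyclic are recalled in Section \ref{nullification}.

\begin{theorem}\label{first-main-theorem}
There is a finite $(n+1)$-connected $p$-torsion complex $Q$ of type $n+1$, with $\pi_{n+2}Q=\Z/p$, which has the following properties.
\begin{enumerate}
\item A space is $Q$-null if and only if it is $\Sigma Z$-null for every $n$-acyclic space $Z$.
\item A connected space is $Q$-acyclic if and only if it is $(n+1)$-connected and $n$-trivial.
\end{enumerate}
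In particular $n+2\le d_n\le n+3$.
\end{theorem}

Thus there is an unstable $L_n^f$ which involves no choices, namely nullification with respect to all suspensions of $n$-acyclic spaces. It is a finite localization, and so it commutes with filtered homotopy colimits. The theorem determines $d_n$ only to within one, and we do not decide between the two values. For $n$-trivial complexes, however, we have a complete answer. Their low dimensional homotopy type is subject to a connectivity condition and to nothing else.

\begin{theorem}\label{second-main-theorem}
Let $B$ be a simply connected space with finitely many nonzero homotopy groups, each of them a finite $p$-group. The following are equivalent.
\begin{enumerate}
\item $B$ is $(n+1)$-connected.
\item For every $N$ there is a finite $n$-trivial complex $R$ and a map $R\to B$ which is an isomorphism on $\pi_j$ for $j\le N$.
\end{enumerate}
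The complexes $R$ in (2) are $K(n)$-acyclic.
\end{theorem}

The number of suspensions needed to obtain a $v_n$-self map cannot be bounded in terms of $n$. For example, the operation $\psi^p$ shows that $S^{2k-1}\cup_{p^r}e^{2k}$ has no $v_1$-self map when $k<r$. The next theorem says that there is a uniform bound if we allow the source of the map to be another finite complex.

\begin{theorem}\label{third-main-theorem}
Let $X$ be a finite $(n+1)$-connected $p$-torsion complex. For every $N$ there is a finite $N$-connected complex $X'$ and a map $X'\to\Sigma X$ which is an isomorphism on $v_i$-periodic homotopy groups and on $K(i)$-homology for all $1\le i\le n$.
\end{theorem}

The proof of Theorem \ref{first-main-theorem} is a descending induction on the dimension of the bottom cell. In Section \ref{mapping-cone} we use the cyclotomic extensions of \cite{CSY2} to construct an infinite $n$-acyclic complex with bottom cell in dimension $n+1$, built from only two cones. In Section \ref{cyclic-maps} we show that suitable inclusions between suspensions of its finite subcomplexes become cyclic after nullification, in the sense of Gottlieb \cite{GOT} and Varadarajan \cite{VAR}. A cyclic map factors through a loop space, and this lets us desuspend once. The argument can be regarded as a version for finite complexes of the key lemma of \cite{B94}. In Section \ref{finite-complexes} we conclude that an Eilenberg--Mac Lane space is a retract of the nullification of a finite complex, and we apply Mather's mapping torus trick \cite{MAT}. Theorems \ref{second-main-theorem} and \ref{third-main-theorem} are proved in Section \ref{postnikov-sections}.

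\section{Nullification}\label{nullification}

We first collect what we need from \cite{B94}, \cite{DF} and \cite{KU}. All spaces are pointed and have the homotopy type of CW complexes, and fibers and colimits are homotopy fibers and pointed homotopy colimits.

Let $A$ be a connected space. A space $T$ is {\em $A$-null} if $T\to\Map(A,T)$ is a weak equivalence. Every space $X$ has a universal map $X\to P_AX$ to an $A$-null space. We say that $X$ is {\em $A$-acyclic} if $P_AX$ is contractible, and that $f$ is a {\em $P_A$-equivalence} if $P_Af$ is an equivalence. If each of $A$ and $A'$ is acyclic for the other, then $P_A=P_{A'}$. The following facts are standard, see \cite[\S\S 2--4]{B94} or \cite[Chapters 1 and 3]{DF}.

\begin{proposition}\label{standard-facts}
Let $A$ and $X$ be connected spaces.
\begin{enumerate}
\item $P_AX$ is obtained from $X$ by repeatedly attaching cones along maps out of the spaces $\Sigma^jA$, $j\ge 0$. Hence $X\to P_AX$ is an isomorphism in every homology theory which vanishes on $A$. If $A$ is $(m-1)$-connected it is an isomorphism on $\pi_j$ for $j<m$.
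\item If $A$ is finite then $P_A$ commutes with filtered colimits. If $X$ is also finite then $P_AX$ is a filtered union of finite complexes $X'\supset X$ for which $X\to X'$ is a $P_A$-equivalence.
\item $P_A$-equivalences are closed under colimits and under smash product with any space. Based and free mapping spaces into an $A$-null space are $A$-null.
\item $P_A\Omega X\simeq\Omega P_{\Sigma A}X$.
\item The fiber of $X\to P_AX$ is $A$-acyclic. A fibration over a connected base with $A$-acyclic fiber is a $P_A$-equivalence.
\end{enumerate}
\end{proposition}

Let $v:\Sigma^dW\to W$ be a $v_i$-self map of a finite complex of type $i$. For a space $X$ it defines a periodic spectrum $\Phi_vX$, whose $rd$th space is $\Map_*(W,X)$ for every $r$. The homotopy groups of $\Phi_vX$ are the $v_i$-periodic homotopy groups $v^{-1}\pi_*(X;W)$. Whether they vanish, or whether a map induces an isomorphism on them, does not depend on $v$. The functor $\Phi_v$ preserves fiber sequences, it vanishes on spaces with finitely many nonzero homotopy groups, and its values are $T(i)$-local. See \cite[\S\S 3--4]{KU}.

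We will use two theorems of Bousfield.

\begin{theorem}[{\cite[\S 7]{B94}}]\label{EM-fiber}
Let $Z$ be a connected $p$-torsion space with $\widetilde H_j(Z;\Z)=0$ for $j<c$ and $H^c(Z;\Z/p)\ne 0$, and let $a\ge 1$. For every connected space $X$ the fiber of
\[P_{\Sigma^{a+1}Z}X\to P_{\Sigma^aZ}X\]
is an Eilenberg--Mac Lane space $K(\pi,c+a)$ with $\pi$ a $p$-torsion group. Furthermore $K(\pi,j)$ is $\Sigma^aZ$-acyclic for every $p$-torsion abelian group $\pi$ and every $j\ge c+a$.
\end{theorem}

\begin{theorem}[{\cite[\S 13]{B94}, \cite[\S 4]{B01}}]\label{high-range}
Let $V$ be a finite $p$-torsion complex of type $n+1$. There is an integer $d$ such that every $d$-connected $n$-trivial space is $\Sigma V$-acyclic.
\end{theorem}

The next two statements are also due in substance to Bousfield. We include the proofs in order to have them in the form that we need.

\begin{proposition}\label{acyclic-class}
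Let $Z$ be an $n$-acyclic space which satisfies the hypotheses of Theorem \ref{EM-fiber} and has a finite complex $V$ of type $n+1$ as a retract. Let $a\ge 1$. Then a connected space is $\Sigma^aZ$-acyclic if and only if it is $(c+a-1)$-connected and $n$-trivial.
\end{proposition}

\begin{proof}
Suppose $X$ is $\Sigma^aZ$-acyclic. By \ref{standard-facts}(1) it is $(c+a-1)$-connected and $p$-torsion. Let $v$ be a $v_i$-self map of $W$, where $1\le i\le n$, and choose $k\ge\max(a,\dim W)$. Let $X_k$ be the fiber of $X\to P_{\Sigma^kZ}X$. By Theorem \ref{EM-fiber} the base has finitely many nonzero homotopy groups, so $\Phi_vX\simeq\Phi_vX_k$.

The space $X_k$ is $\Sigma^kZ$-acyclic. So it is $k$-connected, and by \ref{standard-facts}(4) the space $\Omega^jX_k$ is $Z$-acyclic for $j\le k$. Induction over the cells of $W$, using \ref{standard-facts}(5), shows that $\Map_*(W,X_k)$ is $Z$-acyclic. It is therefore $T(i)$-acyclic. Now $\Phi_vX_k$ is a telescope of desuspensions of $\Sigma^\infty\Map_*(W,X_k)$, so it is $T(i)$-acyclic as well as $T(i)$-local. Thus $\Phi_vX\simeq *$.

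Conversely suppose $X$ is $(c+a-1)$-connected and $n$-trivial. By Theorem \ref{high-range} a sufficiently highly connected cover of $X$ is $\Sigma^aV$-acyclic, and hence $\Sigma^aZ$-acyclic. The corresponding Postnikov section is built by finitely many fibrations from spaces $K(\pi,j)$ with $\pi$ a $p$-torsion group and $j\ge c+a$. The result follows from Theorem \ref{EM-fiber} and \ref{standard-facts}(5).
\end{proof}

\begin{lemma}[See \cite{B82}]\label{lower-bound}
If $Z$ is $n$-acyclic then $\widetilde H_j(Z;\Z)=0$ for $j\le n$.
\end{lemma}

\begin{proof}
The space $Z$ is $K(n)$-acyclic, and so is its infinite symmetric product. This has $K(H_j(Z),j)$ as a retract for every $j\ge 1$. A nonzero $p$-torsion abelian group has a summand $\Z/p^r$ or $\Z/p^\infty$. By \cite{RW}, and the appendix to \cite{JW} when $p=2$, neither $K(\Z/p^r,j)$ nor $K(\Z/p^\infty,j)$ is $K(n)$-acyclic when $j\le n$.
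\end{proof}

\section{An Acyclic Mapping Cone}\label{mapping-cone}

The space $K(\Z/p,n+1)$ is $n$-acyclic, but it is not built from finitely many cones, and in Section \ref{cyclic-maps} the number of cones will matter. In this section we construct a substitute for it.

Let $G=K(\Z/p,n)$, regarded as a topological abelian group. The group $\Gamma=\mathbf{F}_p^\times$ acts on $G$ by automorphisms. Write $S_{T(n)}$ for the $T(n)$-local sphere and $S_{T(n)}[G]$ for the ring spectrum $L_{T(n)}\Sigma^\infty G_+$. We will use the following results of Carmeli, Schlank and Yanovski.

\begin{theorem}[\cite{CSY1}, \cite{CSY2}]\label{cyclotomic}
The space $G$ is $T(i)$-acyclic for $i<n$. There is a $\Gamma$-equivariant splitting of commutative ring spectra
\[S_{T(n)}[G]\simeq S_{T(n)}\times\Lambda,\]
in which the first projection is the augmentation and $\Lambda$ is a $\Gamma$-Galois extension of $S_{T(n)}$. In particular the unit $S_{T(n)}\to\Lambda^{h\Gamma}$ is an equivalence.
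\end{theorem}

The ring $\Lambda$ is the height $n$ cyclotomic extension, denoted $\mathbb{S}_{T(n)}[\omega_p^{(n)}]$ in \cite{CSY2}.

\begin{proposition}\label{two-cone}
There is an $n$-acyclic space $Z=\Sigma C\cup\mathrm{Cone}(D)$, the mapping cone of a map $D\to\Sigma C$, with the following properties.
\begin{enumerate}
\item $C$ is connected with finite skeleta, and $\Sigma C$ is $n$-connected with $\pi_{n+1}\Sigma C=\Z/p$.
\item $D$ is $(n+1)$-connected.
\item $Z$ has a finite complex $V$ of type $n+1$ as a retract.
\end{enumerate}
\end{proposition}

\begin{proof}
Use the suspension coordinate to form the self map $\nu=\sum_{\gamma\in\Gamma}\gamma$ of $\Sigma G$. On reduced homology, which is $p$-torsion, $\nu/(p-1)$ is the projection onto the $\Gamma$-invariants. So the sum of the two inclusions
\[\Sigma G\to\Tel(\nu)\vee\Tel(p-1-\nu)\]
is a homology isomorphism of simply connected spaces, and hence an equivalence. Let $F=\Tel(\nu)$ and let $\iota:F\to\Sigma G$ be the inclusion of this wedge summand followed by $\nu$. The spectrum $\Sigma^\infty\Sigma G$ is split by the idempotent $\nu/(p-1)$. The map $\Sigma^\infty\iota$ factors through the invariant summand, and a check in homology shows that it is an equivalence onto that summand.

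Let $D=F\wedge G$ and let $h$ be the composite
\[F\wedge G\xrightarrow{\iota\wedge 1}\Sigma G\wedge G\to\Sigma G,\]
where the second map is the Hopf construction on the multiplication of $G$. We claim that $h$ is a $T(n)$-equivalence. Identify $L_{T(n)}\Sigma^\infty G$ with the augmentation ideal of $S_{T(n)}[G]$. Up to sign, the Hopf construction induces the suspension of the multiplication on this ideal. By Theorem \ref{cyclotomic} the ideal projects isomorphically to $\Lambda$, compatibly with the multiplication and the action of $\Gamma$. So $h$ induces the suspension of the multiplication map
\[L_{T(n)}(\Lambda^{h\Gamma}\wedge\Lambda)\to\Lambda.\]
This is an equivalence because $\Lambda^{h\Gamma}$ is the unit.

For $i<n$ both $D$ and $\Sigma G$ are $T(i)$-acyclic, and both are $p$-torsion. So the mapping cone of $h$ is $n$-acyclic. The space $D$ is $2n$-connected, and $2n\ge n+1$. Finally choose an $n$-connected finite $p$-torsion complex $V'$ of type $n+1$, which exists by \cite{MIT}. Let $C=G\vee V'$ and $V=\Sigma V'$, and let $D\to\Sigma C$ be $h$ followed by the inclusion.
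\end{proof}

From now on $Z$ denotes this space. It is $n$-connected with $\pi_{n+1}Z=\Z/p$.

\begin{definition}
For $m\ge n+2$ let $P_m$ denote nullification with respect to $\Sigma^{m-n-1}Z$.
\end{definition}

\begin{corollary}\label{properties-of-P}
The functors $P_m$ have the following properties.
\begin{enumerate}
\item A connected space is $P_m$-acyclic if and only if it is $(m-1)$-connected and $n$-trivial.
\item For connected $X$, the fiber of $P_{m+1}X\to P_mX$ is of the form $K(\pi,m)$.
\item For all sufficiently large $m$, $P_m$ is nullification with respect to an iterated suspension of $V$.
\item If $Z'$ is $n$-acyclic then $\Sigma Z'$ is $P_{n+2}$-acyclic.
\end{enumerate}
\end{corollary}

\begin{proof}
The first two statements are Proposition \ref{acyclic-class} and Theorem \ref{EM-fiber}. For the third, apply Proposition \ref{acyclic-class} to $V$ itself, choosing the suspension whose first nonzero homology group is in dimension $m$. It has the same acyclic spaces as $P_m$. For the fourth, Lemma \ref{lower-bound} shows that Proposition \ref{acyclic-class} applies to $Z\vee Z'$ with $c=n+1$. So $\Sigma(Z\vee Z')$ is $(n+1)$-connected and $n$-trivial, and the same is true of its retract $\Sigma Z'$.
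\end{proof}

\section{Cyclic Maps}\label{cyclic-maps}

In this section $A$ is an arbitrary connected space.

\begin{definition}
A map $g:X\to T$ is {\em cyclic} if $(g,1):X\vee T\to T$ extends over $X\times T$.
\end{definition}

\begin{lemma}\label{cyclic-factorization}
Let $X$ be connected and let $T$ be simply connected and $A$-null. Then every cyclic map $g:X\to T$ factors up to homotopy through the natural map $X\to\Omega P_{\Sigma A}\Sigma X$.
\end{lemma}

\begin{proof}
Let $\mathcal{G}$ be the component of the identity in the monoid of unbased self maps of $T$. An extension $X\times T\to T$ is adjoint to a based map $X\to\mathcal{G}$, whose composite with evaluation at the basepoint is $g$. The space $\mathcal{G}$ is $A$-null by \ref{standard-facts}(3), and $\mathcal{G}\simeq\Omega B\mathcal{G}$. So $B\mathcal{G}$ is $\Sigma A$-null. Therefore the adjoint $\Sigma X\to B\mathcal{G}$ factors through $P_{\Sigma A}\Sigma X$, and $g$ factors as
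\[X\to\Omega P_{\Sigma A}\Sigma X\to\mathcal{G}\to T.\qedhere\]
\end{proof}

The next lemma produces cyclic maps. Note that its hypothesis concerns double suspensions while its conclusion concerns single ones.

\begin{lemma}\label{cyclic-criterion}
Let $Y_1\to Y_2\to Y_3$ be maps of connected spaces. Suppose that
\[\Sigma^2Y_j\to\Sigma^2Y_{j+1}\to P_A\Sigma^2Y_{j+1}\]
is null homotopic for $j=1,2$, and that $Y_3$ is the mapping cone of a map into a suspension. Then the composite $g:\Sigma Y_1\to\Sigma Y_3\to P_A\Sigma Y_3$ is cyclic.
\end{lemma}

\begin{proof}
Write $T=P_A\Sigma Y_3$. First observe that for any space $E$ and $j=1,2$, every composite of the form
\begin{equation}\label{smash-null}
\Sigma Y_j\wedge\Sigma E\to\Sigma Y_{j+1}\wedge\Sigma E\to T
\end{equation}
is null homotopic. Indeed it is adjoint to $\Sigma^2Y_j\to\Sigma^2Y_{j+1}\to\Map_*(E,T)$, and the last space is $A$-null.

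The product $\Sigma Y_1\times\Sigma Y_3$ is the mapping cone of the generalized Whitehead product $\Sigma Y_1\wedge Y_3\to\Sigma Y_1\vee\Sigma Y_3$, see \cite{ARK}. By naturality, the obstruction to extending $\Sigma Y_1\vee\Sigma Y_3\to T$ over the product is the composite
\begin{equation}\label{obstruction}
\Sigma Y_1\wedge Y_3\to\Sigma Y_2\wedge Y_3\to\Sigma Y_3\wedge Y_3\xrightarrow{w}T,
\end{equation}
where $w$ is the Whitehead product of $\Sigma Y_3\to T$ with itself.

By hypothesis there is a cofiber sequence $\Sigma E\to Y_3\to\Sigma E'$. Apply it to the right hand smash factor in (\ref{obstruction}). By (\ref{smash-null}) with $j=2$, the map $\Sigma Y_2\wedge Y_3\to T$ is null on $\Sigma Y_2\wedge\Sigma E$. So it factors through a map $\Sigma Y_2\wedge\Sigma E'\to T$. The composite (\ref{obstruction}) then factors through
\[\Sigma Y_1\wedge\Sigma E'\to\Sigma Y_2\wedge\Sigma E'\to T,\]
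which is null by (\ref{smash-null}) with $j=1$.

We therefore have an extension $\Sigma Y_1\times\Sigma Y_3\to T$. Its adjoint is a map $\Sigma Y_3\to\Map(\Sigma Y_1,T)$ to an $A$-null space, so it extends over $T$. The resulting map $\Sigma Y_1\times T\to T$ restricts to $g$ on the first factor. On the second factor it restricts to a self map of $T$ which extends $\Sigma Y_3\to T$, and such a map is homotopic to the identity.
\end{proof}

\section{Finite Complexes}\label{finite-complexes}

We can now carry out the induction. The main step is the following proposition.

\begin{proposition}\label{retract}
Let $m\ge n+2$, and suppose that $P_{m+1}$ is nullification with respect to a finite complex. Then $K(\Z/p,m)$ is a retract of $P_{m+1}X$ for some finite connected complex $X$.
\end{proposition}

\begin{proof}
Let $a=m-n-1\ge 1$ and $A=\Sigma^{a+1}Z$, so that $P_{m+1}=P_A$ and $P_{m+2}=P_{\Sigma A}$.

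Give $D$ a CW structure with no cells in dimensions $1$ through $n+1$. Then $Z$ is the filtered union of finite subcomplexes
\[Z_\alpha=\Sigma C_\alpha\cup\mathrm{Cone}(D_\alpha),\]
where $C_\alpha\subset C$ and $D_\alpha\subset D$ are finite and $C_\alpha$ contains the $(n+1)$-skeleton of $C$. Each $Z_\alpha$ is $n$-connected, and each inclusion $Z_\alpha\to Z$ is an isomorphism on $\pi_{n+1}=\Z/p$.

By hypothesis $P_{m+1}$ commutes with filtered colimits, and $P_{m+1}\Sigma^{a+1}Z$ is contractible. So we can choose four of these subcomplexes, $Z_0\subset Z_1\subset Z_2\subset Z_3$, in such a way that, with $X_j=\Sigma^aZ_j$, the maps
\begin{equation}\label{null-maps}
\Sigma X_j\to\Sigma X_{j+1}\to P_{m+1}\Sigma X_{j+1},\qquad j=0,1,2,
\end{equation}
are null homotopic. Let $T=P_{m+1}X_3$. By \ref{standard-facts}(1) it is $(m-1)$-connected, and $X_0\to T$ is an isomorphism on $\pi_m=\Z/p$.

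Apply Lemma \ref{cyclic-criterion} to $Y_j=\Sigma^{a-1}Z_j$, using (\ref{null-maps}) for $j=1,2$. It shows that $X_1\to T$ is cyclic. By Lemma \ref{cyclic-factorization} the map $X_0\to T$ therefore factors as
\[X_0\to\Omega P_{m+2}\Sigma X_1\to T.\]
By (\ref{null-maps}) for $j=0$, the adjoint $\Sigma X_0\to P_{m+2}\Sigma X_1$ of the first map lifts to the fiber of
\[P_{m+2}\Sigma X_1\to P_{m+1}\Sigma X_1.\]
By \ref{properties-of-P}(2) this fiber is $K(\pi,m+1)$ for some abelian group $\pi$. So $X_0\to T$ factors through $K(\pi,m)$.

On $\pi_m$ this gives homomorphisms $\Z/p\to\pi\to\pi_mT$ whose composite is an isomorphism. Use the first of them to form the composite
\[K(\Z/p,m)\to K(\pi,m)\to T\to K(\pi_mT,m),\]
in which the last map is the Postnikov projection. This composite is an equivalence, so we can take $X=X_3$.
\end{proof}

To pass from a retract to a finite complex we use Mather's trick \cite{MAT}.

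\begin{lemma}\label{mather}
Let $P$ be nullification with respect to a finite connected complex, and suppose $K$ is a retract of $PX$ for a finite connected complex $X$. Then for each $k\ge 0$ there is a finite connected complex $R$ with
\[PR\simeq P(K\wedge S^{2k+1}_+).\]
\end{lemma}

\begin{proof}
Call a connected space $Y$ {\em $P$-finite} if $PY\simeq PR$ for some finite connected complex $R$. If $R$ and $R'$ are finite, then by \ref{standard-facts}(2) any map $R\to PR'$ factors through a finite complex which contains $R'$ and is $P$-equivalent to it. Together with \ref{standard-facts}(3), this shows that pushouts and coequalizers of $P$-finite spaces are $P$-finite.

Let $i:K\to PX$ and $r:PX\to K$ satisfy $ri\simeq 1$. The reduced mapping torus of $ir$ is a coequalizer of two self maps of $PX$, so it is $P$-finite. It is equivalent to the reduced mapping torus of $ri$, which is $K\wedge S^1_+$. This proves the case $k=0$.

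For $k>0$, the sphere $S^{2k+1}$ is the pushout of $S^{2k-1}\leftarrow S^1\times S^{2k-1}\to S^1$. The space $K\wedge(S^1\times S^{2k-1})_+$ is the smash product of $K\wedge S^1_+$ with a finite complex, so it is $P$-finite. The lemma follows by induction on $k$.
\end{proof}

\begin{theorem}\label{finite-generation}
For every $m\ge n+2$ there is a finite complex $Q_m$ with $P_m=P_{Q_m}$. It can be chosen so that $\pi_mQ_m=\Z/p$ and so that an iterated suspension of $V$ is a retract of $Q_m$.
\end{theorem}

\begin{proof}
By \ref{properties-of-P}(3), for large $m$ the functor $P_m$ is nullification with respect to an iterated suspension of $V$. So it is enough to assume that $P_{m+1}=P_{Q'}$ for a finite complex $Q'$, and to construct $Q_m$ with $\pi_mQ_m=\Z/p$ and with $Q'$ as a wedge summand.

Write $K=K(\Z/p,m)$. By Proposition \ref{retract} and Lemma \ref{mather} there is a finite complex $R$ with
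\begin{equation}\label{R}
P_{m+1}R\simeq P_{m+1}(K\wedge S^1_+).
\end{equation}
Let $Q_m=R\vee Q'$. The functor $P_{m+1}$ does not change $\pi_j$ for $j\le m$, and $Q'$ is $m$-connected. So $Q_m$ is $(m-1)$-connected with $\pi_mQ_m=\Z/p$.

The space $K$ is $P_m$-acyclic by \ref{properties-of-P}(1), and hence so is $K\wedge S^1_+$. Every $P_{m+1}$-equivalence is a $P_m$-equivalence, so $R$ and $Q'$ are $P_m$-acyclic. Thus $Q_m$ is $P_m$-acyclic.

It remains to show that $\Sigma^{m-n-1}Z$ is $Q_m$-acyclic. Since $Q'$ is a retract of $Q_m$, every $P_{m+1}$-equivalence is a $P_{Q_m}$-equivalence. So (\ref{R}) shows that $K\wedge S^1_+$ is $Q_m$-acyclic, and hence so is its retract $K$. Now $P_m\Sigma^{m-n-1}Z$ is contractible, so by \ref{properties-of-P}(2) the space $P_{m+1}\Sigma^{m-n-1}Z$ is an Eilenberg--Mac Lane space in dimension $m$. Its homotopy group is $\pi_m\Sigma^{m-n-1}Z=\Z/p$. So $\Sigma^{m-n-1}Z$ is $P_{m+1}$-equivalent to $K$, and it is therefore $Q_m$-acyclic.
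\end{proof}

\begin{proof}[Proof of Theorem \ref{first-main-theorem}]
Let $Q=Q_{n+2}$. It is $\Sigma Z$-acyclic, so by \ref{standard-facts}(1) it is $(n+1)$-connected and $n$-acyclic. It has a suspension of $V$ as a retract, so its type is exactly $n+1$. Statement (2) is \ref{properties-of-P}(1). A $Q$-null space is $\Sigma Z'$-null for every $n$-acyclic $Z'$ by \ref{properties-of-P}(4). The converse holds because $P_Q=P_{\Sigma Z}$ and $Z$ is $n$-acyclic. This proves (1). Finally, the complex $\Sigma Q$ shows that $d_n\le n+3$, and Lemma \ref{lower-bound} shows that $d_n\ge n+2$.
\end{proof}

\section{Postnikov Sections}\label{postnikov-sections}

We first show that the connectivity in Theorem \ref{first-main-theorem} cannot be lowered.

\begin{proposition}\label{sharpness}
A finite $n$-trivial complex is $(n+1)$-connected.
\end{proposition}

\begin{proof}
Let $X$ be such a complex, and suppose its first nonzero homotopy group is $\pi=\pi_{h+1}X$ with $1\le h\le n$. This is a finite $p$-group. There is a fibration
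\[K(\pi,h)\to X'\to X\]
in which $X'$ is $(h+1)$-connected and $h$-trivial. By Theorem \ref{first-main-theorem}(2), with $h$ in place of $n$, the space $X'$ is $K(h)$-acyclic. So the unreduced homology $K(h)_*X'$ has Euler characteristic $1$.

On the other hand, $K(h)_*K(\pi,h)$ is concentrated in even degrees and has rank $|\pi|$, by \cite{RW} and \cite{JW}. Filtering $X'$ by the preimages of the skeleta of the finite complex $X$, we find that the Euler characteristic of $K(h)_*X'$ is $\chi(X)\,|\pi|$. Since $X$ is rationally acyclic, $\chi(X)=1$. So $|\pi|=1$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{second-main-theorem}]
Proposition \ref{sharpness} shows that (2) implies (1). It also shows that a finite $n$-trivial complex is $Q$-acyclic, and therefore $K(n)$-acyclic.

Now suppose $B$ is $(n+1)$-connected. Give $B$ a CW structure with finite skeleta $B^{(j)}$. Choose $m>\max(N,n+2)$ so large that $\pi_iB=0$ for $i\ge m$. Then $P_mB=B$, while $P_{n+2}B$ is contractible by \ref{properties-of-P}(1). By Theorem \ref{finite-generation} the functor $P_{n+2}$ commutes with filtered colimits, so the map
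\[B^{(m+1)}\to P_{n+2}B^{(j)}\]
is null homotopic for some $j\ge m+1$. Hence $B^{(m+1)}\to P_mB^{(j)}$ lifts to the fiber $F$ of $P_mB^{(j)}\to P_{n+2}B^{(j)}$.

By \ref{properties-of-P}(2) we have $\pi_iF=0$ for $i\ge m$, so the lift extends over $B$. The composite
\[B\to F\to P_mB^{(j)}\to P_mB=B\]
agrees with the identity on the $(m+1)$-skeleton, so it is an equivalence. Thus $B$ is a retract of $P_mB^{(j)}$.

Choose $k>N$. By Theorem \ref{finite-generation} and Lemma \ref{mather} there is a finite complex $R$ with $P_mR\simeq P_m(B\wedge S^{2k+1}_+)$. The projection $B\wedge S^{2k+1}_+\to B$ gives a map
\[R\to P_mR\simeq P_m(B\wedge S^{2k+1}_+)\to B,\]
which is an isomorphism on $\pi_j$ for $j\le N$. Since $B\wedge S^{2k+1}_+$ is $P_{n+2}$-acyclic, so is $R$. Hence $R$ is $n$-trivial.
\end{proof}

\begin{proof}[Proof of Theorem \ref{third-main-theorem}]
Choose $M>\max(N,\dim X,n+1)$ and let $B$ be the $M$th Postnikov section of $X$. By Theorem \ref{second-main-theorem} there is a finite $n$-trivial complex $R$ and a map $R\to B$ which is an isomorphism on $\pi_j$ for $j\le M$. The map $X\to B$ lifts to a map $X\to R$, which is again an isomorphism on $\pi_j$ for $j\le M$. Its mapping cone $X'$ is finite and $N$-connected.

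In the cofiber sequence
\[R\to X'\to\Sigma X\]
the first space is $P_{n+2}$-acyclic, so the second map is a $P_{n+2}$-equivalence. By \ref{standard-facts}(5) and \ref{properties-of-P}(1), the fiber of $Y\to P_{n+2}Y$ is $n$-trivial for every connected $Y$. So $X'\to\Sigma X$ is an isomorphism on $v_i$-periodic homotopy groups for $1\le i\le n$. It is an isomorphism on $K(i)$-homology for these $i$ because $R$ is $K(i)$-acyclic.
\end{proof}

\noindent {\bf Remark}. The one case left open is whether a finite $K(n)$-acyclic $p$-torsion complex can have nonzero homology in dimension $n+1$, that is, whether $d_n=n+2$. The cone on the Adams map of \cite{CN} is an example for $n=1$ and $p$ odd. By Proposition \ref{sharpness} a simply connected example must have nonzero $v_i$-periodic homotopy for some $i\le n$, so it cannot be obtained by the method of Section \ref{finite-complexes}. The answer has no effect on the localization functor. If $d_n=n+2$, then by Proposition \ref{acyclic-class} the resulting functor $P_{\Sigma V}$ is the functor $P_Q$ of Theorem \ref{first-main-theorem}.

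\end{document}
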